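\documentclass[12pt]{article}
\usepackage{times}
\usepackage{fullpage}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage{hyperref}
\usepackage[capitalise,nameinlink]{cleveref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Ycal}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1 , #2 \rangle}
\newcommand{\ev}[1]{\langle #1 \rangle}
\newcommand{\qn}[1]{\| #1 \|_{\mathrm{q}}}
\newcommand{\clip}{\mathrm{clip}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\down}{\int^{\downarrow}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
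\crefname{fact}{Fact}{Facts}

\begin{document}
\title{Quantum algorithms for submodular function minimization\\ with a sublinear number of queries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be a submodular function on an $n$-element ground set, given by an evaluation oracle. We show that if $f$ takes integer values of magnitude at most $M$, then a bounded-error quantum algorithm can find an exact minimizer with $\tO(n^{2/3}M^2)$ queries. If $f$ takes real values in $[-1,1]$, a set with value within $\eps$ of the minimum can be found with $\tO(n^{5/6}/\eps^{3/2})$ queries. A randomized algorithm needs $\Omega(n)$ queries for both problems, even for constant $M$ and $\eps$. We also show that without a bound on the values a quantum algorithm needs $\Omega(n)$ queries, which answers a question of Lee, Santha, and Zhang.

Our algorithms come from a quantum speedup for nonsmooth convex optimization. Any convex function that is $1$-Lipschitz in the $\ell_\infty$ norm can be minimized over $[0,1]^n$ to accuracy $\eps$ with $\tO(n^{2/3}/\eps)$ quantum evaluation queries. Classically this takes $\Omega(n)$ queries at constant accuracy, even with access to subgradients.

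The proofs combine Schr\"odinger dynamics with an $\ell_1$ kinetic energy, a barrier that the wave function barely enters, and the adversary bound for state conversion.
\end{abstract}

\newpage
\section{Introduction}
A function $f:2^{[n]}\to\R$ is \emph{submodular} if $f(S\cap T)+f(S\cup T)\le f(S)+f(T)$ for all $S,T\subseteq[n]$. An \emph{evaluation query} names a set $S$ and receives $f(S)$. This paper is about the number of evaluation queries a quantum algorithm needs to minimize $f$. Two lines of work lead to this question, one on cut queries and one on convex optimization, and we state our results alongside each of them.

The best studied submodular function is the cut function of a graph. Lee, Santha, and Zhang \cite{LSZ21} showed that a quantum algorithm can decide connectivity with polylogarithmically many cut queries, whereas a randomized algorithm needs $\Omega(n/\log n)$. Apers et al.\ \cite{AEG22} then computed the edge connectivity of a simple graph with $\tO(\sqrt n)$ quantum cut queries.\footnote{Throughout, $\tO(\cdot)$ suppresses factors polylogarithmic in $n$ and the other parameters in the bound.} Connectivity had been the source of the classical lower bounds for submodular minimization. These results therefore raise the possibility that quantum algorithms can minimize \emph{every} submodular function with fewer queries than any classical algorithm. They use the structure of cut functions in an essential way, however.

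For general submodular functions, exact minimization is possible with $O(n^2\log n)$ classical queries \cite{Jia22}. Fewer queries suffice when the values are bounded. Following Chakrabarty et al.\ \cite{CLSW17}, Axelrod, Liu, and Sidford \cite{ALS20} gave a randomized algorithm that minimizes $f:2^{[n]}\to[-1,1]$ to additive error $\eps$ with $\tO(n/\eps^2)$ queries. This gives an exact algorithm with $\tO(nM^2)$ queries for integer values of magnitude at most $M$. It also improved on the earlier quantum algorithm of Hamoudi et al.\ \cite{HRRS19}, which makes $\tO(n^{5/4}/\eps^{5/2})$ queries. The linear dependence on $n$ is necessary classically, even for functions with three values.

We show that quantum algorithms go below this barrier. An integer-valued submodular function can be minimized exactly with $\tO(n^{2/3}M^2)$ quantum queries (\cref{thm:integer}). A function with values in $[-1,1]$ can be minimized to additive error $\eps$ with $\tO(n^{5/6}/\eps^{3/2})$ quantum queries (\cref{thm:real}). To our knowledge these are the first sublinear bounds for either problem, and the first provable quantum speedups for them.

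In the other direction, \cite{LSZ21} asked for submodular functions whose minimization requires $\Omega(n)$ quantum queries. We give such a family, with values of $O(n\log n)$ bits (\cref{thm:linear}). Thus a sublinear bound must depend on $M$ or $\eps$. For functions with three values we show a lower bound of $\Omega(\sqrt n)$ (\cref{thm:sqrt}).

The second line of work asks if quantum algorithms can speed up black-box convex optimization. Cutting plane methods minimize a convex function of $n$ variables with $\tO(n)$ subgradient queries. A quantum algorithm can extract a subgradient from $\tO(1)$ evaluation queries, and so needs only $\tO(n)$ evaluation queries \cite{CCLW20,AGGW20}. This makes each iteration cheaper but does not reduce the number of iterations. There are two known obstacles to doing better. Garg et al.\ \cite{GKNS21} showed that there is no quantum speedup over gradient descent in the Euclidean setting when the dimension is very large. Childs \cite{Chi26} and Augustino et al.\ \cite{ACF26} recently proved nearly linear quantum lower bounds at high accuracy.

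We show that a speedup does exist on the cube at moderate accuracy. Any convex function that is $1$-Lipschitz in the $\ell_\infty$ norm can be minimized over $[0,1]^n$ to accuracy $\eps$ with $\tO(n^{2/3}/\eps)$ quantum evaluation queries (\cref{thm:convex}). For constant $\eps$, randomized algorithms need $\Omega(n)$ queries even with a subgradient oracle. This is witnessed, after rescaling the cube, by the functions $\max_i s_ix_i$ with hidden signs $s_i$ \cite{GKNS21}. Garg et al.\ observed that this particular family is easy quantumly, by Belovs' group testing algorithm \cite{Bel15}. Our theorem gives a speedup for the entire class.

All of our upper bounds are on query complexity. They pass through the adversary bound, and we make no claim about running time.

\subsection{Our techniques}
We first describe the algorithm for a convex function $F$, taking $\eps$ to be constant and ignoring logarithms. Add a variable $\tau$ and place a wave packet in the epigraph $\{(x,\tau):F(x)\le\tau\}$. The packet evolves for unit time under a Hamiltonian
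\[
H=K+\beta\tau+V \enspace .
\]
Here $K$ is a kinetic energy, the term $\beta\tau$ with $\beta\approx n$ pulls the packet down, and the barrier $V$ keeps it in the epigraph. By convexity, a noticeable part of the potential energy turns into kinetic energy. Measuring $x$ then gives a better point, and we repeat.

Only $V$ depends on the input. The usual cost of simulating $H$ is the operator norm of $V$, which is huge. The adversary bound lets us pay only $\int\|V\psi_t\|\,dt$, where $\psi_t$ is the evolving state. This can be far smaller, because a wave function is small where a barrier is high.

The main work is to prove that it is small for every convex $F$. Inside the epigraph we take $V\approx C/(\tau-F(x))$. For this barrier, $V^2$ is $C$ times the force that the barrier exerts on $\tau$. On average this force balances the pull $\beta$, so the inside contributes about $\sqrt{Cn}$ to $\|V\psi_t\|$. The rest comes from amplitude that $K$ moves across the boundary. We take $K\approx\sum_j|p_j|$, where $p_j$ is the momentum of coordinate $j$. This operator is a sum of hops along single coordinates. From a point outside the epigraph, convexity bounds the total effect of all downhill hops by the $\ell_1$ norm of the gradient, with no dependence on the dimension. We deduce that the outside contributes about $n/C$. Taking $C=n^{1/3}$ balances the two terms at $n^{2/3}$.

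To minimize a submodular function we apply this to its Lov\'asz extension. The difficulty is that one value of the extension depends on $n$ values of $f$. For integer-valued $f$ the subgradients are sparse, and we can evaluate the extension with $\tO(M)$ queries. For real-valued $f$ we split the extension into large terms, which we find by Grover search, and a remainder, which is never computed and is paid for directly in the adversary bound.

\subsection{Related work}
Optimizing by Schr\"odinger dynamics was proposed by Leng et al.\ \cite{LHLW23} under the name quantum Hamiltonian descent. It was analyzed for nonsmooth convex functions in \cite{LZJ25,CHW25}, where the simulation cost is governed by the largest value of the potential. Classical Hamiltonian methods that periodically discard the kinetic energy appear in \cite{TPL19}, and non-quadratic kinetic energies are used in \cite{MPT18}. Our progress bound is an application of the virial identity from mechanics.

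We turn dynamics into a query algorithm with the state conversion theorem of Lee et al.\ \cite{LMR11}, who also used it to simulate continuous-time queries. Charging only for the part of the state on which the oracle acts is the idea behind Las Vegas query complexity \cite{BY23}. Belovs' group testing algorithm \cite{Bel15} was our model for how a wall can affect $n$ coordinates at sublinear cost. Updating a sparse subgradient by binary search is an idea from \cite{CLSW17}.

The functions in our linear lower bound are a simplified form of the layered functions of Chakrabarty, Graur, Jiang, and Sidford \cite{CGJS22}. Quantum lower bounds for related substring oracles appear in \cite{AM14,CMP25}. The quantum query complexity of submodular \emph{maximization}, also raised in \cite{LSZ21}, was recently studied in \cite{JSY26}.

\subsection{Organization}
\cref{sec:pre} collects the tools we need from quantum query complexity and submodular analysis. \cref{sec:wave} defines the Hamiltonian and analyzes its dynamics, with no reference to queries. \cref{sec:convex} turns the dynamics into an algorithm for convex functions. \cref{sec:sfm} gives the upper and lower bounds for submodular functions. We end with open problems.

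\section{Preliminaries and primitives}\label{sec:pre}
We write $[n]=\{1,\dots,n\}$ and $Q=[0,1]^n$. For $x\in\R^n$, the point $\clip(x)\in Q$ is obtained by moving each coordinate to the nearest point of $[0,1]$. The $\ell_\infty$ distance from $x$ to $Q$ is $\dist(x)=\|x-\clip(x)\|_\infty$. Lipschitz constants always refer to the $\ell_\infty$ norm. Inner products are conjugate-linear in the first argument.

Let $\Dcal$ be a finite set of inputs, where an input $f$ is a table with an answer $f(s)$ for each of finitely many queries $s$. A quantum query maps $|s\rangle|b\rangle$ to $|s\rangle|b\oplus f(s)\rangle$. Our algorithms use only $O(\log(n/\eps))$ bits of a real-valued answer. The following norm is the filtered $\gamma_2$ norm of \cite{LMR11}.

\begin{definition}[Query norm]
For a matrix $A$ indexed by $\Dcal\times\Dcal$, let $\qn{A}$ be the minimum of
\[
\max_f\Big(\sum_s\|u_{f,s}\|^2\Big)^{1/2}\cdot\max_g\Big(\sum_s\|v_{g,s}\|^2\Big)^{1/2}
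\]
over all families of vectors with $A(f,g)=\sum_{s:f(s)\ne g(s)}\ip{u_{f,s}}{v_{g,s}}$ for all $f,g\in\Dcal$.
\end{definition}

\begin{fact}[{\cite[Theorems 1.1, 3.4 and 4.1]{LMR11}}]\label{fact:adv}
\leavevmode
\begin{enumerate}
\item Let $(\sigma_f)_{f\in\Dcal}$ be unit vectors such that the matrix $1-\ip{\sigma_f}{\sigma_g}$ has query norm at most $T$, where $T\ge1$. For any $\eta\in(0,1/2)$ there is a quantum algorithm making $O(T\eta^{-O(1)})$ queries whose final state on input $f$ is within distance $\eta$ of $\sigma_f\otimes|0\rangle$.
\item If a function $a$ on $\Dcal$ can be computed with bounded error using $q$ quantum queries, then the matrix $\one[a(f)\ne a(g)]$ has query norm $O(q)$.
\end{enumerate}
\end{fact}

The vectors in the definition and in item~(1) may lie in any Hilbert space, since finitely many vectors span a finite-dimensional subspace.

\begin{lemma}\label{lem:compose}
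Let $(A_c)$ be a finite family of matrices with $\qn{A_c}\le T$. Let $\alpha_{f,c}$ and $\alpha'_{f,c}$ be vectors with $\sum_c\|\alpha_{f,c}\|^2\le a^2$ and $\sum_c\|\alpha'_{f,c}\|^2\le b^2$ for all $f$. Then the matrix $\sum_c\ip{\alpha_{f,c}}{\alpha'_{g,c}}A_c(f,g)$ has query norm at most $abT$.
\end{lemma}

\begin{proof}
Take vectors $u^c_{f,s},v^c_{g,s}$ for $A_c$, scaled so that both factors in the definition are at most $\sqrt T$. Use the vectors $\bigoplus_c\alpha_{f,c}\otimes u^c_{f,s}$ and $\bigoplus_c\alpha'_{g,c}\otimes v^c_{g,s}$.
\end{proof}

\begin{fact}[Grover search \cite{BBHT98}]\label{fact:grover}
If at most $k\ge1$ of $m$ items are marked, then all marked items can be found with error probability $\eta$ using $O(\sqrt{mk}\log(1/\eta))$ quantum queries.
\end{fact}

Let $f$ be submodular with $f(\emptyset)=0$. For an ordering $\pi$ of $[n]$, the \emph{marginal vector} $g_\pi\in\R^n$ has entries $g_\pi(i)=f(S\cup\{i\})-f(S)$, where $S$ is the set of elements before $i$. The \emph{Lov\'asz extension} is $\hat f(x)=g_\pi\cdot x$, where $\pi$ sorts the coordinates of $x\in\R^n$ in decreasing order. Let $S_t(x)=\{i:x_i>t\}$.

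\begin{lemma}\label{lem:lovasz}
Let $f$ be submodular with $f(\emptyset)=0$ and $|f|\le1$.
\begin{enumerate}
\item $\|g_\pi\|_1\le3$ for every $\pi$. In particular, $t\mapsto f(S_t(x))$ has total variation at most $3$.
\item $\hat f$ is convex and $3$-Lipschitz.
\item For $x\in[-B,B]^n$ we have $\hat f(x)=\int_{-B}^Bf(S_t(x))\,dt-Bf([n])$. For $x\in Q$ this equals $\int_0^1f(S_t(x))\,dt$, and so $\min_Q\hat f=\min f$.
\item Given $x\in Q$, with $m$ queries we can estimate $\hat f(x)$ to within $3/m$ and find a set $S$ with $f(S)\le\hat f(x)+3/m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A=\{i:g_\pi(i)>0\}$. Submodularity gives $\sum_{i\in A}g_\pi(i)\le f(A)$, so $\|g_\pi\|_1\le2f(A)-f([n])\le3$. Item~(2) follows from the standard formula $\hat f(x)=\max_\pi g_\pi\cdot x$ \cite{Lov83}, and item~(3) is summation by parts. For item~(4), query $S_{k/m}(x)$ for $0\le k<m$. By item~(1) the average of the answers is within $3/m$ of $\hat f(x)$, and we take the best of these sets.
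\end{proof}

\section{Descending with a wave packet}\label{sec:wave}
In this section we show that unit-time evolution under a suitable Hamiltonian improves a given point, and that the input-dependent part of the Hamiltonian has small norm on the evolving state.

\begin{definition}[Admissible function]
A function $F:\R^n\to\R$ is \emph{admissible} if it is convex, $1$-Lipschitz, and satisfies $F(\clip(x))\le F(x)$ for all $x$. We denote its minimum by $F^*$, and let $x^*\in Q$ be a minimizer.
\end{definition}

Fix an accuracy $\eps\in(0,1)$ and a scale $\Delta\in[\eps,1]$. Let $N=n+1$ and
\begin{gather*}
\ell=\lceil c_1\ln(2n/\eps)\rceil,\qquad \delta=e^{-\ell},\qquad R=5\ell,\\
w=\frac{\Delta}{c_2\ell},\qquad \beta=\frac{\ell N}{w^2},\qquad C=\ell N^{1/3},\qquad E=\beta\Delta,\qquad \Lambda=E^6 \enspace .
\end{gather*}
Here $w$ will be the width of the packet, $E$ its energy, and $\Lambda$ the largest slope of the barrier. The constant $c_2\ge20$ is fixed in \cref{lem:progress}, and $c_1$ is then taken sufficiently large. Until $c_2$ is fixed, constants hidden by $O(\cdot)$ are independent of $c_1$ and $c_2$. As $E\le c_2^2\ell^3\cdot2n/\eps$, for large $c_1$ we have
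\begin{equation}\label{eq:params}
\frac{\ell N}{w}=\beta w\le E\le\beta\le\frac\Lambda4,\qquad c_2\le\ell\le C\le\beta w^2,\qquad \delta\le\Lambda^{-3} \enspace .
\end{equation}

\begin{definition}[Valid start]
A point $z^0=(x^0,\tau^0)\in Q\times\R$ is a \emph{valid start} for $F$ at scale $\Delta$ if $F(x^0)-F^*\le\Delta$ and $F(x^0)+6w\le\tau^0\le F(x^0)+8w$.
\end{definition}

For the rest of the section we fix an admissible $F$ and a valid start $z^0$, and let $\gamma=F(x^0)-F^*$.

\subsection{The Hamiltonian}
We work in $L^2(\R^N)$ and write $z=(x,\tau)$, so that $z_N=\tau$. Let $p_j=-i\partial_j$.

\paragraph{Kinetic energy.} Let $\mu$ be the measure $ds/(\pi s^2)$ on $\{s:\delta\le|s|\le w\}$. Define the bounded operator
\[
(K\psi)(z)=\sum_{j=1}^N\int\big(\psi(z)-\psi(z+se_j)\big)\,\mu(ds) \enspace .
\]
Equivalently, $K=\sum_jk(p_j)$, where
\[
k(p)=\frac2\pi\int_\delta^w\frac{1-\cos ps}{s^2}\,ds=\frac{2|p|}\pi\int_{\delta|p|}^{w|p|}\frac{1-\cos u}{u^2}\,du \enspace .
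\]
Extending the first integral to $(0,\infty)$ gives $|p|$, and the second expression is easy to differentiate. We obtain
\begin{equation}\label{eq:symbol}
0\le k(p)\le|p|\le k(p)+\frac2w+\delta p^2,\qquad pk'(p)\le k(p)+\frac2w \enspace .
\end{equation}

\paragraph{Barrier.} Let $\varphi(u)=\frac12\big(\Lambda u+\sqrt{\Lambda^2u^2+4C\Lambda}\big)$. This function is positive, increasing and convex, and all its derivatives of order at least one are bounded. It is the inverse of the map $v\mapsto v/\Lambda-C/v$ on $(0,\infty)$, which gives
\begin{equation}\label{eq:phi}
\varphi(u)\ge\Lambda u,\qquad \varphi(u)\le\frac C{|u|}\ \text{ for }u<0,\qquad \varphi'=\frac{\Lambda\varphi^2}{\varphi^2+C\Lambda}\le\min\Big\{\Lambda,\frac{\varphi^2}C\Big\} \enspace .
\end{equation}
Moreover, if $v=\varphi(u)$ and $v'=\varphi(u')$, then
\begin{equation}\label{eq:diff}
u-u'=(v-v')\Big(\frac1\Lambda+\frac C{vv'}\Big) \enspace .
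\end{equation}

Let $F_\delta$ be the convolution of $F$ with a smooth even probability density supported in $[-\delta,\delta]^n$. It is convex and $1$-Lipschitz, its derivatives of order at least one are bounded, and $F\le F_\delta\le F+\delta$. Define
\[
G(z)=F_\delta(x)-\tau,\qquad V=\varphi(G),\qquad P=\beta(\tau-F^*)+V,\qquad H=K+P \enspace .
\]
The constant $\beta F^*$ only contributes a global phase. The functions $G$ and $P$ are convex, and $\|\nabla G\|_1\le2$. Since $\beta G\le V/4$,
\begin{equation}\label{eq:Plower}
P=\beta(F_\delta(x)-F^*)-\beta G+V\ge\beta(F(x)-F^*)+\tfrac34V \enspace .
\end{equation}

\paragraph{The state.} Fix a smooth real function $\chi$ of unit $L^2$ norm supported in $[-1,1]$. Let
\[
\psi_0(z)=\prod_{j=1}^Nw^{-1/2}\chi\big((z_j-z^0_j)/w\big),\qquad \psi_t=e^{-itH}\psi_0 \enspace .
\]
We write $\ev{A}_t=\ip{\psi_t}{A\psi_t}$. For every $m$, the operator $K$ is bounded and $e^{-itP}$ is a strongly continuous group on the space with norm $\sum_{|a|,|b|\le m}\|z^a\partial^b\psi\|$. Hence $e^{-itH}$ is also such a group. Thus $\psi_t$ is a smooth path of Schwartz functions, which justifies the differentiations below.

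\begin{lemma}\label{lem:basic}
Let $D(z)=\|z-z^0\|_\infty$. The following hold for all $t\in[0,1]$.
\begin{enumerate}
\item $\ev H_t=\beta\gamma+O(\beta w)$, $\ \|H\psi_t\|=O(E)$, and $\|H^2\psi_t\|=O(E^2)$.
\item $\|p_j\psi_t\|=O(\Lambda)$ and $\ev{|p_j|}_t\le\ev{k(p_j)}_t+O(1/w)$ for every $j$.
\item $\|(1+D)\one_{D>R}\,\psi_t\|\le\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The quantities in item~(1) are conserved, so take $t=0$. Both $\psi_0$ and $K\psi_0$ are supported in the box $D\le2w$. On this box $G\le\delta-2w\le-w$, so $V\le C/w\le\beta w$ and $\varphi'(G)\le C/w^2\le\beta$. Thus on this box $P=\beta\gamma+O(\beta w)=O(E)$ and $|\partial_jP|\le2\beta$. By \cref{eq:symbol} we have $\|K\xi\|\le\sum_j\|\partial_j\xi\|$ for any $\xi$, and $K$ commutes with derivatives. Therefore
\[
\|K\psi_0\|=O(N/w),\qquad \|K^2\psi_0\|=O(N^2/w^2),\qquad \|KP\psi_0\|=O(EN/w+\beta N) \enspace .
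\]
Item~(1) follows because $N/w\le\beta w\le E$ and $\beta N\le(\beta w)^2$.

For item~(2), we have $\frac d{dt}p_j\psi_t=-iHp_j\psi_t-(\partial_jP)\psi_t$ and $|\partial_jP|\le\beta+\Lambda$. Hence $\|p_j\psi_t\|\le O(1/w)+\beta+\Lambda=O(\Lambda)$. The second claim now follows from \cref{eq:symbol} and $\delta\Lambda^2\le1$.

For item~(3), fix $j$ and let $\lambda(z)=\min\{|z_j-z_j^0|,m\}$. The vector $\xi_t=e^\lambda\psi_t$ satisfies $\frac d{dt}\xi_t=-i(H+e^\lambda Ke^{-\lambda}-K)\xi_t$. Only hops in coordinate $j$ change $\lambda$, so
\[
\|e^\lambda Ke^{-\lambda}-K\|\le\int(e^{|s|}-1)\,\mu(ds)\le\frac4\pi\ln\frac w\delta\le2\ell \enspace .
\]
Thus $\|\xi_t\|\le e^{2\ell+1}$. Letting $m\to\infty$ and summing over $j$ gives $\|e^D\psi_t\|\le\sqrt Ne^{2\ell+1}\le e^{3\ell}$. Finally, $(1+D)e^{-D}\le e^{-4\ell}$ when $D>5\ell$.
\end{proof}

\subsection{Progress}
\begin{lemma}\label{lem:progress}
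There is a constant $c_0\in(0,1)$ with the following property. Choose $t\in[0,1]$ uniformly, and then $(x,\tau)$ with density $|\psi_t|^2$. If $\gamma\ge\Delta/2$, then with probability at least $c_0/\ell$ we have $F(x)\le F(x^0)-c_0\Delta/\ell$.
\end{lemma}

\begin{proof}
Let $z^*=(x^*,F^*+2w)$. Then $\|z^*-z^0\|_\infty\le2$ and $G(z^*)\le-w$, so $P(z^*)\le3\beta w$. Define
\[
A(t)=\sum_{j=1}^N\mathrm{Re}\,\ip{(z_j-z_j^*)\psi_t}{p_j\psi_t} \enspace .
\]
As $\psi_0$ is real, $A(0)=0$. The relations $i[H,z_j]=k'(p_j)$ and $i[H,p_j]=-\partial_jP$ give the virial identity
\[
A'(t)=\sum_j\ev{p_jk'(p_j)}_t-\ev{(z-z^*)\cdot\nabla P}_t \enspace .
\]
By convexity, $(z-z^*)\cdot\nabla P(z)\ge P(z)-3\beta w$. Using \cref{eq:symbol} and $\ev P_t=\ev H_t-\ev K_t$, we get $A'(t)\le2\ev K_t-\beta\gamma+O(\beta w)$. With $\kappa=\int_0^1\ev K_t\,dt$, this gives
\begin{equation}\label{eq:Aupper}
A(t)\le2\kappa-\beta\gamma t+O(\beta w) \enspace .
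\end{equation}

Next we bound $|A(t)|$ by the kinetic energy. Fix $j$. Let $a$ be the function of $z_j$ that equals $z_j-z_j^*$ when $|z_j-z_j^0|\le R$ and is extended continuously by constants. By \cref{lem:basic}, replacing $z_j-z_j^*$ with $a$ changes the $j$th term of $A(t)$ by $O(\delta\Lambda)=O(1)$. For any $\xi$,
\[
\ip\xi{|p_j|\xi}=\frac1{2\pi}\int_\R\|\xi(\cdot+se_j)-\xi\|^2\,\frac{ds}{s^2} \enspace .
\]
We have $|a|\le2R$, and a shift by $s$ changes $a$ by at most $\min\{|s|,2R\}$. Hence $\ip{a\psi_t}{|p_j|a\psi_t}\le8R^2\ev{|p_j|}_t+O(R)$. By Cauchy--Schwarz in momentum space,
\[
|\ip{a\psi_t}{p_j\psi_t}|\le\ip{a\psi_t}{|p_j|a\psi_t}^{1/2}\ev{|p_j|}_t^{1/2}=O(R)\big(\ev{|p_j|}_t+1\big) \enspace .
\]
Summing over $j$ and using item~(2) of \cref{lem:basic} gives $|A(t)|=O(\ell\ev K_t+\ell N/w)=O(\ell\ev K_t+\beta w)$.

Combine this with \cref{eq:Aupper} and integrate over $t\in[0,1]$ to obtain $\beta\gamma=O(\ell\kappa+\beta w)$. That is, $\kappa\ge8c_0\beta\gamma/\ell-O(\beta w)$ for an absolute constant $c_0\in(0,1)$. By \cref{eq:Plower},
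\[
\mathbb E[F(x)-F^*]\le\frac1\beta\int_0^1\ev P_t\,dt=\frac{\ev H_0-\kappa}\beta\le\gamma-\frac{8c_0\gamma}\ell+O(w) \enspace .
\]
We now fix $c_2$ so that the $O(w)$ term is at most $2c_0\Delta/\ell$. Let $s=c_0\Delta/\ell$. If $\gamma\ge\Delta/2$, the expectation is at most $\gamma-2s$. By Markov's inequality, the probability that $F(x)-F^*>\gamma-s$ is at most $(\gamma-2s)/(\gamma-s)\le1-s/\gamma\le1-c_0/\ell$.
\end{proof}

\subsection{The norm of the barrier on the state}
The next lemma is the source of the speedup.

\begin{lemma}\label{lem:barrier}
$\displaystyle\Big(\int_0^1\|V\psi_t\|^2\,dt\Big)^{1/2}=O\Big(\sqrt{C\beta}+\frac{\ell E}C\Big)=O\Big(\frac{\ell^3n^{2/3}}\Delta\Big)$.
\end{lemma}

\begin{proof}
Let $U=V^3/(V^2+C\Lambda)$. By the formula for $\varphi'$ in \cref{eq:phi},
\begin{equation}\label{eq:split}
V^2=C\varphi'(G)+UV \enspace .
\end{equation}
The first term dominates inside the epigraph, and the second outside. Fix $t$, write $\psi=\psi_t$, and let $Y=\|V\psi\|$ and $X=\ev{UV}_t^{1/2}$.

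A \emph{hop} is a pair $(z,z')$ with $z'=z+se_j$. We write $\down$ for integration over downhill hops:
\[
\down\Phi=\sum_j\iint\omega(z,z')\,\Phi(z,z')\,\mu(ds)\,dz \enspace ,
\]
where $\omega(z,z')$ is $1$, $\frac12$ or $0$ according as $G(z')$ is less than, equal to, or greater than $G(z)$. Let $d\xi=\xi(z)-\xi(z')$. As $\mu$ is symmetric, $\ip\xi{K\psi}=\down\overline{d\xi}\,d\psi$. Define
\[
Z=\down V(z')\,|d\psi|^2 \enspace .
\]

We need two facts about downhill hops. First, convexity gives $dG\le-s\,\partial_jG(z)$, which is positive for at most one sign of $s$. Thus for every $z$,
\begin{equation}\label{eq:down}
\sum_j\int\omega(z,z')\,dG\;\mu(ds)\le\|\nabla G(z)\|_1\cdot\frac1\pi\ln\frac w\delta\le\ell \enspace .
\end{equation}
Second, let $\rho=1-V(z')/V(z)\in[0,1]$. By \cref{eq:diff} we have $\rho\le dG\cdot V(z')/C$, and so
\begin{equation}\label{eq:ratio}
\rho\le\sqrt\rho\le\sqrt{dG}\,\sqrt{V(z')/C} \enspace .
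\end{equation}

Let $(W,a)$ be either $(V,1)$ or $(U,3)$. On a downhill hop,
\[
0\le W(z)-W(z')\le a\rho\,W(z) \enspace .
\]
For $W=U$ this holds because $U$ is increasing and $U/V^3$ is decreasing in $V$, so that $1\ge U(z')/U(z)\ge(1-\rho)^3\ge1-3\rho$. Now
\[
\ip{W\psi}{K\psi}=\down W(z')\,|d\psi|^2+\down\big(W(z)-W(z')\big)\,\overline{\psi(z)}\,d\psi \enspace .
\]
By \cref{eq:ratio}, Cauchy--Schwarz, and \cref{eq:down}, the last integral has absolute value at most
\[
a\Big(\down|W(z)\psi(z)|^2\,dG\Big)^{1/2}\Big(\frac ZC\Big)^{1/2}\le a\,\|W\psi\|\sqrt{\ell Z/C} \enspace .
\]
Together with $P\ge\frac34V$, this shows that
\begin{equation}\label{eq:key}
\mathrm{Re}\,\ip{W\psi}{H\psi}\ge\tfrac34\ev{WV}_t+\down W(z')\,|d\psi|^2-a\,\|W\psi\|\sqrt{\ell Z/C} \enspace .
\end{equation}

First take $W=V$. As $C\ge\ell$, the right side of \cref{eq:key} is at least $\frac34Y^2+Z-Y\sqrt Z\ge Z/2$. The left side is at most $Y\|H\psi\|$. By \cref{lem:basic},
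\begin{equation}\label{eq:Z}
Z=O(EY) \enspace .
\end{equation}

Next take $W=U$. As $U\le V$ we have $\|U\psi\|\le X$, so the right side of \cref{eq:key} is at least $\frac34X^2-3X\sqrt{\ell Z/C}$. The left side is at most $\|UV^{-1/2}\psi\|\,\|V^{1/2}H\psi\|$. For the first factor,
\[
\frac{U^2}V=UV\cdot\frac V{V^2+C\Lambda}\le\frac{UV}{\sqrt\Lambda}=\frac{UV}{E^3} \enspace .
\]
For the second, the operator inequality $V\le\frac43H$ gives $\|V^{1/2}H\psi\|^2\le\frac43\|H\psi\|\,\|H^2\psi\|=O(E^3)$. The left side is therefore $O(X)$, and we conclude that $X=O(1+\sqrt{\ell Z/C})$.

By \cref{eq:split,eq:Z} we now have $Y^2\le C\ev{\varphi'(G)}_t+O(1+\ell EY/C)$. As $\ell E/C\ge1$, this implies
\[
Y^2=O\big(C\ev{\varphi'(G)}_t+(\ell E/C)^2\big) \enspace .
\]
It remains to average over $t$. We have $\frac d{dt}\ev{p_N}_t=-\ev{\partial_\tau P}_t=\ev{\varphi'(G)}_t-\beta$ and $\ev{p_N}_0=0$. Also $\ev{p_N}_1\le\ev H_1+O(1/w)=O(E)$ by \cref{lem:basic}, since $P\ge0$. Thus $\int_0^1\ev{\varphi'(G)}_t\,dt\le\beta+O(E)=O(\beta)$. This proves the first bound, and the second follows by substituting the parameters.
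\end{proof}

\section{A quantum algorithm for minimizing a convex function}\label{sec:convex}
In this section we turn the dynamics into a query algorithm. So that it also applies to Lov\'asz extensions, we allow the value of the function to have two parts: one that can be computed, and a remainder of small query norm.

Let $h\in(\delta/2,\delta]$ and $B\in[R+2,2R+4)$ be powers of two, and let $\Gcal=h\Z^n\cap[-B,B]^n$. Like $\ell$ and $\delta$, this grid depends only on $n$ and $\eps$.

\begin{definition}[Evaluable family]\label{def:eval}
Let $\Dcal$ be a finite set of inputs, with an admissible function $F_f$ for each $f\in\Dcal$. For $q\ge1$ and $\theta\ge0$, the family is \emph{$(q,\theta)$-evaluable} if for every $x\in\Gcal$ there are functions $a_x,r_x:\Dcal\to\R$ such that
\begin{enumerate}
\item $|F_f(x)-a_x(f)-r_x(f)|\le\delta$ for all $f$,
\item $a_x$ can be computed with bounded error using $q$ quantum queries,
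\item the matrix $r_x(f)-r_x(g)$ has query norm at most $\theta$, and
\item if $x\in Q$, then $F_f(x)$ can be estimated to within $\eps/\ell^2$ with $O(q\ell^2/\eps)$ deterministic queries.
\end{enumerate}
\end{definition}

\subsection{The step subroutine}
\begin{lemma}[Step]\label{lem:step}
For a $(q,\theta)$-evaluable family there is a quantum algorithm Step$(z^0,\Delta)$ that makes $\tO(qn^{2/3}/\eps+\theta n/\eps^2)$ queries and outputs a point $x'\in\Gcal\cap Q$. If $z^0$ is a valid start for $F_f$ at scale $\Delta$ and $F_f(x^0)-F_f^*\ge\Delta/2$, then with probability at least $c/\ell$ we have $F_f(x')\le F_f(x^0)-c\Delta/\ell$, where $c=c_0/2$.
\end{lemma}

\begin{proof}
We design the algorithm for the set of inputs for which $z^0$ is a valid start. On other inputs it makes the same number of queries, with no guarantee on the output. For an input $f$ in this set, let $V_f$ and $\psi_{f,t}$ be as in \cref{sec:wave}. Note that $K$ and $\psi_0$ do not depend on $f$.

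We first discretize the barrier. Let $\hat z=(\hat x,\hat\tau)$ be the point of $h\Z^N$ nearest to $z$, and define
\[
\tilde V_f(z)=\begin{cases}\varphi\big(a_{\hat x}(f)+r_{\hat x}(f)-\hat\tau\big)&\text{if }D(z)\le R,\\0&\text{otherwise.}\end{cases}
\]
Where $D\le R$ we have $|\tilde V_f-V_f|\le3\Lambda\delta$. Everywhere $V_f\le\Lambda(1+2D)$, because $G(z^0)<0$ and $\varphi(0)\le\Lambda$. By item~(3) of \cref{lem:basic}, it follows that $\|(\tilde V_f-V_f)\psi_{f,t}\|\le5\Lambda\delta$. Let $\tilde\psi_{f,t}$ be the evolution of $\psi_0$ under $K+\beta\tau+\tilde V_f$. Duhamel's formula gives
\begin{equation}\label{eq:close}
\|\tilde\psi_{f,t}-e^{-it\beta F_f^*}\psi_{f,t}\|\le5\Lambda\delta\qquad\text{for }t\in[0,1] \enspace .
\end{equation}
As $\|\tilde V_f\|_\infty=O(\Lambda\ell)$ and $\delta\le\Lambda^{-3}$, we get $\|\tilde V_f\tilde\psi_{f,t}\|\le\|V_f\psi_{f,t}\|+O(1)$. By \cref{lem:barrier}, there is a number $\Ycal=\tO(n^{2/3}/\eps)$ with $\int_0^1\|\tilde V_f\tilde\psi_{f,t}\|^2dt\le\Ycal^2$ for all $f$.

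The state we prepare is the unit vector $\sigma_f\in L^2([0,1]\times\R^N)$ given by $\sigma_f(t,z)=\tilde\psi_{f,t}(z)$. The Hamiltonians for $f$ and $g$ differ by the bounded operator $\tilde V_f-\tilde V_g$, so $\frac d{dt}\ip{\tilde\psi_{f,t}}{\tilde\psi_{g,t}}=i\ip{\tilde\psi_{f,t}}{(\tilde V_f-\tilde V_g)\tilde\psi_{g,t}}$. Partition the box $D\le R$ into finitely many cells $I$ according to the value of $\hat z$. Let $v_{f,I}$ be the value of $\tilde V_f$ on $I$, and let $\alpha_{f,I}$ be the restriction of $\sqrt{1-t}\,\sigma_f$ to $[0,1]\times I$. Integrating twice over time gives
\begin{equation}\label{eq:gram}
1-\ip{\sigma_f}{\sigma_g}=-i\sum_I\ip{\alpha_{f,I}}{\alpha_{g,I}}\,(v_{f,I}-v_{g,I}) \enspace ,
\end{equation}
where $\sum_I\|\alpha_{f,I}\|^2\le1$ and $\sum_I\|v_{f,I}\alpha_{f,I}\|^2\le\Ycal^2$.

We bound the query norm of this matrix. Fix a cell, drop the subscripts $I$ and $\hat x$, and let $b_f=v_f/\sqrt{C\Lambda}$. By \cref{eq:diff},
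\begin{equation}\label{eq:two}
v_f-v_g=(v_f-v_g)\,\one[a(f)\ne a(g)]+\frac{v_fv_g}C\cdot\frac{\one[a(f)=a(g)]}{1+b_fb_g}\cdot\big(r(f)-r(g)\big) \enspace .
\end{equation}
By item~(2) of \cref{fact:adv} and two applications of \cref{lem:compose}, the first term contributes $O(q\Ycal)$ to the query norm of \cref{eq:gram}.

For the second term, note that $v_f=\varphi(u)$ for some $|u|\le2R+1$. Since $\varphi(u)\varphi(-u)=C\Lambda$ and $\varphi(2R+1)\le1/\delta$, we have $b_f\in[\delta,1/\delta]$. Write
\[
\frac1{1+b_fb_g}=\int_0^\infty\frac{e^{-s/b_f}\sqrt{s+\delta}}{b_f}\cdot\frac{e^{-sb_g}}{\sqrt{s+\delta}}\,ds \enspace .
\]
The first factor has squared $L^2$ norm $\frac14+\frac\delta{2b_f}\le1$. The second has squared $L^2$ norm at most $\int_0^\infty e^{-2s\delta}\,ds/(s+\delta)=O(\ell)$. Also $\one[a(f)=a(g)]$ is an inner product of unit vectors. Tensoring these vectors with $v_{f,I}\alpha_{f,I}$ and $v_{g,I}\alpha_{g,I}$ and applying \cref{lem:compose}, we see that the second term of \cref{eq:two} contributes $O(\theta\sqrt\ell\,\Ycal^2/C)=\tO(\theta n/\eps^2)$.

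By \cref{fact:adv} we can therefore prepare $\sigma_f$ to within distance $1/\ell^2$ with the stated number of queries. We then measure $x'=\clip(\hat x)$. This measurement has finitely many outcomes and does not depend on the input. As $F_f$ is admissible, $F_f(x')\le F_f(x)+h$. By \cref{eq:close}, the distribution of $x'$ is within total variation distance $O(1/\ell^2)$ of the one obtained from $\psi_{f,t}$. The claim follows from \cref{lem:progress} when $c_1$ is large enough.
\end{proof}

\begin{algorithm}
\caption{Minimize$(\eps)$}\label{alg:min}
\hspace*{\algorithmicindent}\textbf{Input:} Oracle for an input $f$ from a $(q,\theta)$-evaluable family.\\
\hspace*{\algorithmicindent}\textbf{Output:} A point $x^0\in Q$ with $F_f(x^0)\le F_f^*+\eps$.
\begin{algorithmic}[1]
\State Let $\mathrm{est}(x)$ denote the estimate of $F_f(x)$ from item~(4) of \cref{def:eval}
\State $x^0\gets0$, $\Delta\gets1$
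\While{$\Delta>\eps$}
  \For{$\lceil\ell/c\rceil$ rounds}
    \State $z^0\gets(x^0,\mathrm{est}(x^0)+7w)$
    \State Run Step$(z^0,\Delta)$ $\ell^2$ times and let $x'$ be the output with the least estimate
    \If{$\mathrm{est}(x')\le\mathrm{est}(x^0)-2\eps/\ell^2$}
      \State $x^0\gets x'$
    \EndIf
  \EndFor
  \State $\Delta\gets\Delta/2$
\EndWhile
\State \Return $x^0$
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:general}
For a $(q,\theta)$-evaluable family, \cref{alg:min} makes $\tO(qn^{2/3}/\eps+\theta n/\eps^2)$ queries and with probability at least $9/10$ outputs $x\in Q$ with $F_f(x)\le F_f^*+\eps$.
\end{theorem}

\begin{proof}
There are $O(\ell^2)$ rounds, each with $O(\ell^2)$ estimates and calls to Step. This gives the query bound.

The test for updating $x^0$ ensures that $F_f(x^0)$ never increases. We show that with high probability $F_f(x^0)-F_f^*\le\Delta$ whenever the while condition is checked. This holds initially as $F_f$ is $1$-Lipschitz. Suppose it holds at the start of an iteration. Since $\eps/\ell^2\le w$, every $z^0$ in this iteration is a valid start.

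Consider a round in which $F_f(x^0)-F_f^*\ge\Delta/2$. By \cref{lem:step}, except with probability $e^{-c\ell}$ some output improves on $x^0$ by $c\Delta/\ell$. For $c_1$ large this is at least $4\eps/\ell^2$, so $x'$ passes the test and improves on $x^0$ by at least $c\Delta/(2\ell)$. After $\lceil\ell/c\rceil$ rounds the gap is therefore at most $\Delta/2$. The total error probability is $O(\ell^2e^{-c\ell})$, which is at most $1/10$ for $c_1$ large.
\end{proof}

\subsection{Applications}
\begin{theorem}\label{thm:convex}
Let $F_0:\R^n\to\R$ be convex and $1$-Lipschitz in the $\ell_\infty$ norm. There is a bounded-error quantum algorithm that finds $x\in[0,1]^n$ with $F_0(x)\le\min_{[0,1]^n}F_0+\eps$ after $\tO(n^{2/3}/\eps)$ evaluation queries. It suffices that the oracle is accurate to within $(\eps/2n)^{O(1)}$.
\end{theorem}

\begin{proof}
Suppose that the oracle is accurate to within $\delta/2$. Subtract its answer at the origin from $F_0$ and from all answers, and round the answers on $\Gcal$ to multiples of $\delta$. Only finitely many tables arise in this way. For each table $f$ choose one function $F_1$ that can give rise to it, and let $F_f=(F_1+\dist)/2$. This function is admissible. The family is $(1,0)$-evaluable, with $a_x(f)=(f(x)+\dist(x))/2$ and $r_x=0$.

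By \cref{thm:general} we find a point within $2\eps$ of optimal for $F_1$ on $Q$. As $|F_0-F_1|\le3\delta$ on $Q$, it is within $2\eps+6\delta$ of optimal for $F_0$. Rescaling $\eps$ finishes the proof.
\end{proof}

\begin{corollary}
Let $\mathcal K$ be a convex body with $[-r,r]^n\subseteq\mathcal K\subseteq[-1,1]^n$, and let $\|u\|_1\le1$. A bounded-error quantum algorithm can minimize $u\cdot x$ over $\mathcal K$ to additive error $\eps$ with $\tO(n^{2/3}/(r\eps))$ membership queries.
\end{corollary}

\begin{proof}
Let $\nu(x)=\min\{s\ge1:x\in s\mathcal K\}$. This function is convex and $(1/r)$-Lipschitz, and binary search evaluates it to the accuracy we need with logarithmically many membership queries. The function $F_0(x)=u\cdot x+\nu(x)-1$ equals $u\cdot x$ on $\mathcal K$, and is at least $u\cdot x/\nu(x)$ everywhere because $|u\cdot x/\nu(x)|\le1$. Minimize $F_0$ over $[-1,1]^n$ by \cref{thm:convex}, after rescaling, and divide the result by an upper estimate of $\nu(x)$.
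\end{proof}

\section{Minimizing submodular functions}\label{sec:sfm}
For a submodular $f$ with $f(\emptyset)=0$ and $|f|\le1$, define $F_f=(\hat f+3\,\dist)/6$. By \cref{lem:lovasz} this function is admissible and satisfies item~(4) of \cref{def:eval}. The same lemma turns a point $x\in Q$ with $F_f(x)\le F_f^*+\eps$ into a set $S$ with $f(S)\le\min f+9\eps$, using $\lceil1/\eps\rceil$ queries. It remains to evaluate $\hat f$ on the grid.

\subsection{Integer-valued functions}
\begin{lemma}\label{lem:sparse}
Let $f:2^{[n]}\to\{-M,\dots,M\}$ be submodular with $f(\emptyset)=0$. Given the marginal vector of one ordering, we can compute the marginal vector of any other ordering with $O(M\log^2n)$ deterministic queries.
\end{lemma}

\begin{proof}
First suppose that $g_\pi$ is known and that $\pi'$ is obtained from $\pi$ by moving a set $A$ to the front, keeping the order within $A$ and within its complement. Elements of $A$ only lose predecessors, and the other elements only gain predecessors. By submodularity, $g_{\pi'}-g_\pi$ is nonnegative on $A$ and nonpositive elsewhere. It is an integer vector of $\ell_1$ norm at most $6M$, so it has at most $6M$ nonzero entries.

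The sum of $g_{\pi'}$ over an interval of $\pi'$ is a difference of two values of $f$. Thus two queries tell us if an interval inside $A$, or inside its complement, contains a nonzero entry of $g_{\pi'}-g_\pi$. Binary search finds all these entries and their values with $O(M\log n)$ queries.

By radix sort, any ordering can be reached from any other with $\lceil\log_2n\rceil$ such moves.
\end{proof}

\begin{theorem}\label{thm:integer}
There is a bounded-error quantum algorithm that finds a minimizer of a submodular function $f:2^{[n]}\to\{-M,\dots,M\}$ after $\tO(n^{2/3}M^2)$ evaluation queries.
\end{theorem}

\begin{proof}
By subtracting $f(\emptyset)$ and doubling $M$, we may assume that $f(\emptyset)=0$. The marginal vector of the ordering $1,\dots,n$ has at most $3M$ nonzero entries. By \cref{fact:grover} we learn it with error probability $1/10$ using $O(\sqrt{nM})$ queries.

Let $\Dcal$ be the set of all submodular functions of this type that have the marginal vector we found, and associate $F_{f/M}$ with $f\in\Dcal$. By \cref{lem:sparse} we can evaluate $\hat f$ exactly at any point, so this family is $(O(M\log^2n),0)$-evaluable. Apply \cref{thm:general} with $\eps=1/(10M)$. We obtain a set $S$ with $f(S)\le\min f+9/10$, which is a minimizer.
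\end{proof}

\subsection{Real-valued functions}
Now let $f$ be real-valued, with $f(\emptyset)=0$ and $|f|\le1$. Round the answers of the oracle to multiples of $\delta/(nB)$, and let $\Dcal$ be the finite set of tables that arise. For each table $\tilde f\in\Dcal$ choose one such submodular function $f$ that gives rise to it, and associate $F_f$ with $\tilde f$. The estimate in item~(4) of \cref{def:eval} tolerates this rounding.

\begin{lemma}\label{lem:dyadic}
For every $L\ge1$, this family is $(\tO(L),\tO(1/L))$-evaluable.
\end{lemma}

\begin{proof}
Fix $x\in\Gcal$. Let $2^J=2B/h$, so that $J=O(\ell)$, and let $y_k=\tilde f(S_{-B+kh}(x))$ for $0\le k<2^J$. The set $S_t(x)$ changes only when $t$ is a multiple of $h$. By \cref{lem:lovasz},
\begin{equation}\label{eq:riemann}
\frac16\Big(2B\cdot2^{-J}\sum_ky_k-B\tilde f([n])+3\,\dist(x)\Big)
\end{equation}
is within $\delta$ of $F_f(x)$. The set changes at most $n$ times, so the sequence $(y_k)$ has total variation at most $4$.

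For $1\le j\le J$ and $0\le i<2^{j-1}$, let $d_{j,i}=y_{(2i+1)2^{J-j}}-y_{2i\cdot2^{J-j}}$. Comparing the averages of $y$ over successive dyadic subgrids gives
\[
2^{-J}\sum_ky_k=y_0+\sum_{j=1}^J2^{-j}\sum_id_{j,i} \enspace ,
\]
and $\sum_i|d_{j,i}|\le4$ for each $j$. Substitute this into \cref{eq:riemann}. Call $d_{j,i}$ \emph{large} if $|d_{j,i}|\ge2^j/L^2$, and \emph{small} otherwise. Let $r_x$ be the contribution of the small terms, and let $a_x$ be everything else.

At level $j$ there are $2^{j-1}$ terms, of which at most $4L^2/2^j$ are large. If this number is less than one there is nothing to find. Otherwise \cref{fact:grover} finds all large terms with error probability $1/(3J)$ using $\tO(L)$ queries. Thus $a_x$ can be computed with $\tO(L)$ queries.

For the remainder, fix $j$ and let $\rho_i$ be $d_{j,i}$ if this term is small, and $0$ otherwise. Then $2^{-j}\sum_i\rho_i^2\le4/L^2$. For two tables $\tilde f,\tilde g$ we have
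\[
2^{-j}\sum_i\big(\rho_i(\tilde f)-\rho_i(\tilde g)\big)=\sum_i2^{-j}\big(\rho_i(\tilde f)-\rho_i(\tilde g)\big)\,\one[\rho_i(\tilde f)\ne\rho_i(\tilde g)] \enspace .
\]
Each $\rho_i$ can be computed with two queries, so each indicator matrix has query norm $O(1)$. Applying \cref{lem:compose} twice, with the scalars $2^{-j/2}\rho_i$ on one side and $2^{-j/2}$ on the other, shows that this matrix has query norm $O(1/L)$. Summing over $j$ gives $\theta=O(BJ/L)$.
\end{proof}

\begin{theorem}\label{thm:real}
Let $f:2^{[n]}\to[-1,1]$ be submodular. There is a bounded-error quantum algorithm that finds a set $S$ with $f(S)\le\min f+\eps$ after $\tO(n^{5/6}/\eps^{3/2})$ evaluation queries.
\end{theorem}

\begin{proof}
Replace $f$ with $(f-f(\emptyset))/2$. By \cref{lem:dyadic} and \cref{thm:general}, with
\[
\tO\Big(\frac{Ln^{2/3}}\eps+\frac n{L\eps^2}\Big)
\]
queries we find a set within $O(\eps)$ of optimal for the chosen function with the same table as $f$. The two functions differ by at most $\delta$, so the set is also within $O(\eps)$ of optimal for $f$. Take $L=n^{1/6}/\sqrt\eps$ and rescale $\eps$.
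\end{proof}

\subsection{Lower bounds}
The first bound applies to both of the problems above, for constant $M$ and $\eps$. Its quantum part follows the lower bound for search with wildcards \cite{AM14}.

\begin{theorem}\label{thm:sqrt}
Finding a minimizer of a submodular function $f:2^{[n]}\to\{0,1,2\}$ with bounded error requires $\Omega(n)$ randomized queries and $\Omega(\sqrt n)$ quantum queries.
\end{theorem}

\begin{proof}
For $A\subseteq[n]$ let $f_A(S)=\one[S\not\subseteq A]+\one[A\not\subseteq S]$. Both terms are submodular, and $A$ is the unique minimizer. A decision tree of depth $T$ has at most $3^T$ leaves, so it is correct on at most $3^T$ of these $2^n$ inputs. This gives the randomized bound.

Let $\Gamma$ be the adjacency matrix of the hypercube on the sets $A$, and let $\Gamma_S$ keep only the edges $\{A,A'\}$ with $f_A(S)\ne f_{A'}(S)$. The spectral adversary bound \cite{BSS03} says that $\Omega(\|\Gamma\|/\max_S\|\Gamma_S\|)$ quantum queries are needed. We have $\|\Gamma\|=n$. An edge on which $\one[S\not\subseteq A]$ changes joins a superset of $S$ to a set that is not a superset, and each set of the second kind lies on at most one such edge. These edges thus form vertex-disjoint stars, and their adjacency matrix has norm at most $\sqrt n$. The second term is symmetric, so $\|\Gamma_S\|\le2\sqrt n$.
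\end{proof}

We now remove the bound on the values. We identify sets with their characteristic vectors.

\begin{lemma}\label{lem:layered}
For every $y\in\{0,1\}^n$ there is an integer-valued submodular function $f_y$ with values of $O(n\log n)$ bits such that $\min f_y=y_n$. The value $f_y(S)$ depends only on $S$ and on the first position, if any, in which $S$ and $y$ differ.
\end{lemma}

\begin{proof}
Let $m_i=(4n)^{n+1-i}$. We define functions $f_i$ on the subsets of $\{i,\dots,n\}$, starting from $f_{n+1}(\emptyset)=y_n$. With $T=S\setminus\{i\}$, let
\[
f_i(S)=\begin{cases}f_{i+1}(T)&\text{if }S_i=y_i,\\m_i(n-|T|)&\text{if }S_i=1\text{ and }y_i=0,\\m_i(1+|T|)&\text{if }S_i=0\text{ and }y_i=1.\end{cases}
\]
We claim that $f_i$ is submodular with values in $[0,nm_i]$. Suppose this holds for $f_{i+1}$. The range of $f_i$ is then as claimed, and $f_i$ is submodular on the sets containing $i$ and on the sets not containing $i$. The marginal $f_i(T\cup\{i\})-f_i(T)$ has the form $\text{constant}-m_i|T|\pm f_{i+1}(T)$. This is non-increasing in $T$ because $m_i\ge nm_{i+1}$, which proves the claim.

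Let $f_y=f_1$. If $S=y$ the value is $y_n=S_n$. Otherwise it is at least $4$, and is determined by $S$ and the first position of disagreement.
\end{proof}

\begin{theorem}\label{thm:linear}
Any bounded-error quantum algorithm that computes the minimum value of a submodular function on $n$ elements makes $\Omega(n)$ evaluation queries.
\end{theorem}

\begin{proof}
Run the algorithm on $f_y$ for a uniformly random $y$, and view its state as a vector-valued function $\xi$ of $y$, with $\|\xi\|^2=\mathbb E_y\|\xi(y)\|^2=1$. Let $\Pi_k$ be the projector onto functions that depend only on $y_1,\dots,y_k$. Let $D_0=\Pi_0$ and $D_k=\Pi_k-\Pi_{k-1}$, and let $\Gamma=\sum_kkD_k$. We track $\ip\xi{\Gamma\xi}$. It is initially $0$, and it is not changed by unitaries that do not depend on the input.

The query operator is a direct sum of unitaries $O_S$, one for each query $S$. Fix $S$ and $j<k$, and let $\mathcal E$ be the projector onto those $y$ that agree with $S$ in the first $k-1$ positions. By \cref{lem:layered}, $O_S(I-\mathcal E)D_j\xi$ depends only on $y_1,\dots,y_{k-1}$, so it is annihilated by $D_k$. Hence
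\[
\|D_kO_SD_j\|\le\|\mathcal E\Pi_j\|=2^{-(k-1-j)/2} \enspace .
\]
The same bound holds for $O_S^\dagger$. We have $[\Gamma,O_S]=\sum_{j,k}(k-j)D_kO_SD_j$, and the terms with a given value of $k-j$ have orthogonal domains and orthogonal ranges. Thus
\[
\|[\Gamma,O_S]\|\le2\sum_{m\ge1}m\,2^{-(m-1)/2}<24 \enspace ,
\]
and each query changes $\ip\xi{\Gamma\xi}$ by less than $24$.

Let $\xi$ be the final state and let $\Pi$ project onto the event that the output is $y_n$. Then $\|\Pi\xi\|\ge\sqrt{2/3}$, whereas $\|\Pi\Pi_{n-1}\xi\|\le1/\sqrt2$. It follows that $\|D_n\xi\|\ge1/10$, and so $\ip\xi{\Gamma\xi}\ge n/100$.
\end{proof}

\section{Concluding remarks}
We have shown that bounded submodular functions, and Lipschitz convex functions on the cube, can be minimized with polynomially fewer quantum queries than classical ones. Our upper and lower bounds do not match, and several questions remain.
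\begin{enumerate}
\item Can the dependence on $n$ in \cref{thm:convex,thm:integer,thm:real} be reduced to $\sqrt n$? For the first two, the only loss is the term $\ell E/C$ in \cref{lem:barrier}, which charges the hops across the barrier to the entire energy of the packet.
\item Can these query bounds be achieved in polynomial time?
\item With no bound on the values, is \cref{thm:linear} tight up to logarithmic factors? Does a linear lower bound hold for integer values of size polynomial in $n$?
\item Is there a sublinear quantum algorithm for convex minimization at constant accuracy over every convex body, and not only over the cube?
\end{enumerate}

\end{document}
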